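\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\newtheorem{outline}[thm]{Outline}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\rk}{\operatorname{rk}}

\title[Rigidity of Coxeter groups and buildings]{Quasi-isometric rigidity of almost all Coxeter groups and their buildings}
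\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quasi-isometry between two buildings lies at bounded distance from a unique isomorphism, provided their Coxeter diagrams satisfy two combinatorial conditions. The conditions do not involve the labels of the diagrams, and they hold for almost every finite graph. The buildings may be thin or thick, and they need not be locally finite or admit a group action. Consequently, almost every Coxeter group is virtually isomorphic to each finitely generated group quasi-isometric to it. For buildings of these types we also obtain Mostow rigidity of uniform lattices, and we show that the ground field is a quasi-isometry invariant among the corresponding complete Kac--Moody groups over finite fields.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Coxeter groups are the basic examples of groups generated by torsion, and one would like to know how much of such a group can be recovered from its large-scale geometry. In general, little can be recovered. Stark~\cite{stark} constructed a one-ended hyperbolic group that is quasi-isometric to a right-angled Coxeter group although no group commensurable to it is generated by torsion. She posed the problem of finding the classes of right-angled Coxeter groups for which quasi-isometric rigidity does hold. In this paper, we show that rigidity is the typical behavior among all Coxeter groups, right-angled or not. The reason is a rigidity property shared by every building whose Weyl group is the given group.

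Quasi-isometric rigidity of buildings is well understood in two geometries. Kleiner--Leeb~\cite{kleinerleeb} proved it for thick irreducible Euclidean buildings of dimension at least two with Moufang boundary. Bourdon--Pajot~\cite{bourdonpajot} and Xie~\cite{xie} proved it for Fuchsian buildings with cocompact lattices. The problem for other nonpositively curved complexes is discussed by Farb--Hruska--Thomas~\cite{fht}. Known rigid Coxeter groups include non-uniform lattices in real hyperbolic space of dimension at least three, by Schwartz~\cite{schwartz}, and the right-angled groups defined by thick generalized polygons, which Bounds--Xie~\cite{boundsxie} showed act on Fuchsian buildings; see also~\cite{hu}. For other Coxeter groups, most work has concerned quasi-isometry invariants; see \cite{bhs-thick, dani, cdek, ckr}. We know of no earlier rigidity theorem for a thick irreducible building that is neither Euclidean nor Gromov hyperbolic.

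Let $(W,S)$ be a Coxeter system with $S$ finite and nonempty. Its {\it diagram} is the graph with vertex set $S$ in which $s$ and $t$ are neighbors if they do not commute; the edge is then labeled by the order $m_{st} \in \{3,4,\ldots,\infty\}$ of $st$. (For a right-angled group this is the complement of the defining graph.) For $A \subset S$, let $A^\perp$ be the set of elements of $S \setminus A$ with no neighbor in $A$. Let $\cS$ be the class of Coxeter systems that satisfy the following two conditions.
\begin{itemize}
\item[(S1)] If $A \subset S$ and $|A| \leq 30$, then every $s \in S \setminus A$ has a neighbor in $A^\perp$.
\item[(S2)] If $A \subset S$ and $|A| \leq 5$, then $A^\perp$ spans a connected subgraph of the diagram.
\end{itemize}
We view a building as its set of chambers with the gallery metric. The main result of the paper is the following.

\begin{thm} \label{thm:main}
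Let $\Delta$ and $\Delta'$ be buildings whose types are in $\cS$. For every $\kappa \geq 1$ there exists $C$ such that every $\kappa$-quasi-isometry $\Delta \to \Delta'$ is within distance $C$ of an isomorphism of buildings. Distinct isomorphisms $\Delta \to \Delta'$ are at infinite distance.
\end{thm}

Isomorphisms are allowed to relabel the generators. No assumption is made on the thickness of the buildings or on their automorphism groups. Conditions (S1) and (S2) do not involve the labels, so the theorem applies equally to right-angled and to simply laced types. An explicit family is given in Example~\ref{ex:plane}. The next result shows that the conditions hold for almost every graph, and that they hold for a random graph as soon as its density passes the threshold for connectivity.

\begin{thm} \label{thm:random}
Let $\epsilon>0$ and suppose $(1+\epsilon) (\log n)/n \leq p(n) \leq 1-n^{-1/40}$. Form a graph on $n$ vertices by including each edge independently with probability $p(n)$. With probability tending to one, every labeling of this graph is the diagram of a Coxeter system in $\cS$.
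\end{thm}

In particular, for fixed $m \geq 3$, the proportion of Coxeter systems in $\cS$ among those of rank $n$ with all $m_{st} \leq m$ tends to one. The same is true if the label $\infty$ is also allowed. The lower bound on $p(n)$ is sharp: if $p(n) \leq (1-\epsilon)(\log n)/n$, there is with high probability a central generator, and the last assertion of Theorem~\ref{thm:main} fails. Random Coxeter groups were studied by Charney--Farber~\cite{charneyfarber} and Deibel~\cite{deibel}. Behrstock--\c{C}i\c{c}eksiz--Falgas-Ravry~\cite{bcf} proved a different rigidity property, uniqueness of the cubical coarse median, for random right-angled Coxeter groups.

A Coxeter group with its word metric is a thin building, so we obtain the following. Here $\Aut(W,S)$ is the finite group of symmetries of the labeled diagram.

\begin{cor} \label{cor:coxeter}
Let $(W,S) \in \cS$.
\begin{enumerate}
\item The quasi-isometry group of $W$ is $W \rtimes \Aut(W,S)$.
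\item A finitely generated group is quasi-isometric to $W$ if and only if its quotient by some finite normal subgroup is isomorphic to a finite-index subgroup of $W \rtimes \Aut(W,S)$.
\item If $(W',S') \in \cS$, then $W$ and $W'$ are quasi-isometric if and only if their labeled diagrams are isomorphic.
\end{enumerate}
\end{cor}

Thus, changing a single label changes the quasi-isometry type of such a group, although all cocompact hyperbolic triangle groups are quasi-isometric. For thick buildings we have the following consequences.

\begin{cor} \label{cor:thick}
Let $\Delta$ and $\Delta'$ be locally finite buildings whose types are in $\cS$.
\begin{enumerate}
\item Every finitely generated group quasi-isometric to $\Delta$ acts properly and cocompactly on $\Delta$.
\item Every isomorphism between uniform lattices in $\Aut(\Delta)$ and $\Aut(\Delta')$ is induced by an isomorphism $\Delta \to \Delta'$.
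\item If complete Kac--Moody groups over $\F_q$ and $\F_{q'}$ with Weyl groups in $\cS$ are quasi-isometric, then $q=q'$ and their buildings are isomorphic.
\end{enumerate}
\end{cor}

The class $\cS$ contains only systems of large rank. Our methods say nothing about small diagrams or about word hyperbolic Coxeter groups, and we have not optimized the constants.

Rigidity proofs in higher rank usually begin with top-dimensional quasiflats \cite{kleinerleeb, bks, huang, bhs-flats}; see \cite{hks, bbp} for other kinds of quasiflats. We work instead with the smallest unbounded residues. Their limits separate the asymptotic cone, although they have dimension at most four, and we use this to show that quasi-isometries preserve them. The use of separating subsets of asymptotic cones follows Kapovich--Leeb~\cite{kapovichleeb} and Behrstock--Minsky~\cite{behrstockminsky}, and our main tool for producing such subsets is the Grid Lemma of Caprace--Marquis~\cite{capracemarquis}. We then recover the chambers from the inclusion and commutation relations among residues of small rank. This last step is in the spirit of the work of Bestvina--Kleiner--Sageev~\cite{bks} and Huang~\cite{huang} on right-angled Artin groups.

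\subsection*{Outline} Section~\ref{sec:prelims} collects background. Separating subsets of asymptotic cones are constructed in Section~\ref{sec:sep}. In Section~\ref{sec:residues} we show that quasi-isometries preserve certain residues. Theorem~\ref{thm:main} and its corollaries are proven in Section~\ref{sec:rigidity}, and Theorem~\ref{thm:random} is proven in Section~\ref{sec:random}.

\section{Preliminaries} \label{sec:prelims}

A {\it $\kappa$-quasi-isometry} is a map $f$ with $\kappa$-dense image such that $d(x,y)/\kappa - \kappa \leq d(f(x),f(y)) \leq \kappa\, d(x,y) + \kappa$. The closed $c$-neighborhood of a set $U$ is denoted $N_c(U)$. We write $U \preceq V$ if $U \subset N_c(V)$ for some $c$, and $U \approx V$ if $U \preceq V \preceq U$. Quasi-isometries preserve both relations.

\subsection{Coxeter groups}

A general reference is~\cite{davis}. For $J \subset S$, let $W_J = \langle J \rangle$, and let
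\[ \p J = S \setminus (J \cup J^\perp) \]
be the set of vertices outside $J$ that have a neighbor in $J$. The set $J$ is {\it spherical} if $W_J$ is finite. A connected non-spherical set $J$ is {\it affine} if $W_J$ is virtually abelian and {\it indefinite} otherwise. Proper subsets of an affine set are spherical. We use the following facts.
\begin{itemize}
\item[(C1)] \cite{deodhar}, \cite[Section 3.1]{krammer}. Let $J$ be connected and non-spherical. If $I \subsetneq J$, then $W_I$ has infinite index in $W_J$. The centralizer of $W_J$ is $W_{J^\perp}$. If $w^{-1}W_Jw = W_I$ for some $I \subset S$, then $I=J$ and $w \in W_{J \cup J^\perp}$.
\item[(C2)] \cite{speyer}. If $J$ is connected and non-spherical, and a word lists each element of $J$ once, then all powers of this word are reduced.
\item[(C3)] (Lann\'er; see \cite[Section 6.9]{davis}.) A minimal non-spherical set is connected, and it is affine or has at most five elements.
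\end{itemize}

Each reflection of $W$ determines a {\it wall}, which partitions $W$ into two half-spaces. A geodesic passes through each wall at most once. The distance from an element to a coset $gW_J$ is the number of walls separating them. A wall {\it cuts} a set if the set meets both half-spaces. A wall cuts $gW_J$ if and only if its reflection lies in $gW_Jg^{-1}$. Two distinct walls {\it cross} if all four intersections of their half-spaces are nonempty; equivalently, their reflections generate a finite group. So, a wall that separates $U$ from $V$ crosses every wall that cuts both $U$ and $V$.

A {\it chain} is a sequence of walls bounding strictly nested half-spaces. There is a bound on the size of a set of pairwise crossing walls~\cite{nibloreeves}. Hence, Ramsey's theorem gives the following.
\begin{itemize}
\item[(C4)] For every $N$ there exists $D$ so that any $D$ walls separating two given elements include a chain of $N$ walls.
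\end{itemize}

A {\it parabolic subgroup} of rank $|J|$ is a conjugate of $W_J$. Nested parabolic subgroups of the same rank are equal. The smallest parabolic subgroup containing the reflections in walls $H$ and $H'$ is denoted $\Pc(H,H')$. We call a chain of at least two walls {\it uniform with closure $P$} if $\Pc(H,H')=P$ for all distinct walls $H,H'$ in the chain. In this case $P = gW_Jg^{-1}$ with $J$ connected and non-spherical, since two reflections generating an infinite group lie in the same irreducible factor of $P$. The next theorem is a special case of the Grid Lemma, which builds on~\cite{caprace}.

\begin{thm}[{\cite[Lemma 2.8]{capracemarquis}}] \label{thm:grid}
There exists $N = N(W,S) \geq 2$ with the following property. Suppose each wall of a chain $K_1, \ldots, K_N$ crosses each wall of a uniform chain $H_1, \ldots, H_N$ with closure $P$. Then either $P$ is of affine type and contains the reflections in the walls $K_i$, or the reflection in some $K_i$ centralizes $P$.
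\end{thm}

\subsection{Buildings}

We follow \cite[Chapter 5]{abramenkobrown}. A building $\Delta$ of type $(W,S)$ is a set of chambers with a Weyl distance $\delta: \Delta \times \Delta \to W$, and $d(x,y)$ is the word length of $\delta(x,y)$. A gallery is minimal if and only if its type is a reduced word. An {\it isomorphism} is a bijection $\phi:\Delta \to \Delta'$ for which there is an isomorphism $\sigma$ of Coxeter systems with $\delta'(\phi(x),\phi(y)) = \sigma(\delta(x,y))$.

The {\it residue} of {\it type} $J$ and {\it rank} $|J|$ through $x$ is $R_J(x) = \{y \mid \delta(x,y) \in W_J\}$. It is convex, and it is a building of type $(W_J,J)$. We use the following facts; see \cite[Chapter 5]{abramenkobrown}, \cite{dressscharlau}, and \cite[Chapter 21]{mpw}.
\begin{itemize}
\item[(B1)] Every finite minimal gallery lies in an apartment, which is a copy of $W$. If $I \subset J^\perp$, then $R_{I \cup J}(x) = R_I(x) \times R_J(x)$ with the sum metric.
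\item[(B2)] Nearest-point projection $\proj_R$ onto a residue $R$ is well defined and $1$-Lipschitz. A finite family of pairwise intersecting residues has a common chamber.
\item[(B3)] If $R$ and $Q$ are residues, then $\proj_R Q$ is a residue, equal to $R \cap Q$ if this is nonempty. Each of its chambers is at distance $d(R,Q)$ from $Q$. The residues $R$ and $Q$ are {\it parallel} if $\proj_R Q = R$ and $\proj_Q R = Q$. The residues $\proj_R Q$ and $\proj_Q R$ are always parallel. If two parallel residues meet an apartment, their intersections with it have the same stabilizer in $W$.
\item[(B4)] If $R$ and $Q$ have types $I$ and $J$, then $\delta(R \times Q)$ is a double coset $W_IwW_J$. If $w$ is its shortest element, then each of its elements can be written as $awb$, with $a \in W_I$, $b \in W_J$, and lengths adding.
\end{itemize}

If $J$ is connected and non-spherical and $R = R_J(x)$, let $P(R) = R_{J \cup J^\perp}(x)$.

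\begin{lemma} \label{lemma:residues}
Let $R$ and $Q$ be residues, and let $J$ be the type of $R$.
\begin{enumerate}
\item For every chamber $z$, $d(z, \proj_R Q) \leq d(z,R) + d(z,Q)$. Hence, a set $U$ satisfies $U \preceq \proj_R Q$ if and only if $U \preceq R$ and $U \preceq Q$.
\item If $J$ is connected and non-spherical, then the residues parallel to $R$ are the residues of type $J$ in $P(R)$. Moreover, $R \preceq Q$ if and only if one of them is contained in $Q$.
\item If $R \cap Q = \emptyset$, then some $v \in S \setminus J$ belongs to the type of every residue that meets both $R$ and $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the chamber $\proj_R \proj_Q z$ is within $d(z,Q)$ of $\proj_R z$, and $\proj_RQ \preceq Q$ by (B3). The first statement of (2) follows from (B1), (B3), and (C1). If $R \preceq Q$, then $R \preceq \proj_R Q$ by (1), so $\proj_R Q = R$ by (C1). Thus, $R$ is parallel to $\proj_Q R$. The converse is clear. For (3), the element $w$ in (B4) is nontrivial, and we take $v$ to be the first letter of a reduced word for $w$.
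\end{proof}

\subsection{Atoms and cores}

\begin{defn}
An {\it atom} is a minimal non-spherical subset of $S$ with at most five elements. A {\it core} is a connected subset of $S$ that contains an atom. Residues of these types are called {\it atomic residues} and {\it core residues}. A core that is not an atom is indefinite.
\end{defn}

\begin{lemma} \label{lemma:overlap}
There exists $D_0 = D_0(W,S)$ with the following property. Let $R$ be an atomic residue and $Q$ a residue. If $N_c(R) \cap N_c(Q)$ has diameter greater than $4c+D_0$, then $R \preceq Q$. If $Q$ is also atomic, then $R$ and $Q$ are parallel.
\end{lemma}
\begin{proof}
Let $D_0$ bound the diameters of spherical residues. By Lemma~\ref{lemma:residues}(1), the residue $\proj_R Q \subset R$ has diameter greater than $D_0$. So it is not spherical, and it equals $R$. The last statement follows from Lemma~\ref{lemma:residues}(2).
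\end{proof}

\begin{lemma} \label{lemma:atoms}
Let $(W,S) \in \cS$.
\begin{enumerate}
\item If $|A| \leq 26$ and $s \notin A$, there is an atom $B \subset A^\perp$ with $s \in \p B$.
\item If $|A| \leq 6$, then $A^\perp$ contains atoms $B_1, \ldots, B_5$ with $B_i \subset B_j^\perp$ for $i \neq j$.
\item If $B$ is an atom, then $B^\perp$ is a core that is not an atom, and $B^{\perp\perp} = B$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (S1), choose a neighbor $e \in A^\perp$ of $s$. For $i = 1, \ldots, 4$, choose a neighbor $e_i$ of $e$ in $(A \cup \{s, e_1, \ldots, e_{i-1}\})^\perp$. The set $\{e,e_1, \ldots, e_4\}$ has a vertex of valence four, so it is not spherical and contains an atom $B$. Since the $e_i$ commute, $e \in B$. This proves (1). Condition (S1) forces $|S|>31$, so (2) follows by applying (1) five times. The first statement of (3) follows from (2) and (S2), and the second follows from (S1).
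\end{proof}

\subsection{Asymptotic cones}

Fix a non-principal ultrafilter. Limits are taken along it, and statements about an index $n$ are meant for almost every $n$. An {\it asymptotic cone} $X$ of $\Delta$ is the ultralimit of the spaces $(\Delta, d/r_n)$, for some base chambers and some scales $r_n \to \infty$. It is a complete geodesic space. A {\it leaf of type $J$} is a nonempty subset of $X$ of the form $\lim R_n$, where each $R_n$ is a residue of type $J$. Leaves are closed. A leaf of spherical type is a point, and all other leaves are unbounded. A leaf is {\it atomic} if $J$ is an atom.

\begin{lemma} \label{lemma:dim}
Let $\lambda \subset X$ be an atomic leaf, and let $E \subset X$ be homeomorphic to $\R^m$ with $m \geq 6$. Then $E \setminus \lambda$ is path connected.
\end{lemma}
\begin{proof}
An atomic residue is uniformly quasi-isometric to its Davis realization, which is a CAT(0) complex of dimension at most four \cite[Chapter 18]{davis}. An ultralimit of CAT(0) spaces of geometric dimension at most four has geometric dimension at most four \cite{capracelytchak}, and compact subsets of such a space have topological dimension at most four \cite[Theorem A]{kleiner}. The set $E \cap \lambda$ is closed in $E$, so it is a countable union of compact sets and has dimension at most four. A subset of dimension at most $m-2$ does not disconnect $\R^m$ \cite[Chapter IV]{hurewiczwallman}.
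\end{proof}

\section{Separating sets in asymptotic cones} \label{sec:sep}

In this section, $(W,S)$ is an arbitrary Coxeter system of finite rank.

\begin{defn}
Let $T \subset S$. A {\it $T$-gallery} is a minimal gallery whose type is a word in $T$. It is {\it $k$-full} if it is a concatenation of $k$ galleries, each of which uses every letter of $T$.
\end{defn}

\begin{lemma} \label{lemma:chain}
Let $T$ be connected and non-spherical. For every $m$ there exists $k$ so that every $k$-full $T$-gallery in $W_T$ passes through a uniform chain of $m$ walls with closure $W_T$.
\end{lemma}
\begin{proof}
We may assume $W = W_T$. Let $N$ be given by Theorem~\ref{thm:grid}, let $D$ be given by (C4), and assume $m \geq 2N$. If $k$ is large, we can mark as many steps of the gallery as we like so that the part between consecutive marked steps is $4D$-full. By (C4) and Ramsey's theorem, the walls of the marked steps include a chain $H_1, \ldots, H_m$, listed in order along the gallery, for which all the groups $\Pc(H_i,H_j)$ with $i \neq j$ have the same rank. A coset cut by $H_1$ and $H_m$ is cut by every $H_i$, so $\Pc(H_i,H_j) \leq \Pc(H_1,H_m)$. Hence, the chain is uniform. Let $gW_Jg^{-1}$ be its closure. It remains to show $J=T$.

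Let $Q = gW_{J \cup J^\perp}$, a coset cut by every $H_i$. Let $u$ be a chamber of the gallery between $H_N$ and $H_{N+1}$. A wall separating $u$ from $Q$ separates $Q$ from the part of the gallery before $u$ or from the part after $u$. So it crosses all of $H_1, \ldots, H_N$ or all of $H_{N+1}, \ldots, H_{2N}$. If $d(u,Q) \geq 2D$, there is a chain of $N$ such walls for which the same alternative holds. By Theorem~\ref{thm:grid} and (C1), the reflection in one of them lies in $gW_{J \cup J^\perp}g^{-1}$. This wall cuts $Q$, which is absurd. Thus, $d(u,Q)<2D$.

It follows that the part of the gallery between $H_N$ and $H_{N+1}$ passes through fewer than $4D$ walls that do not cut $Q$. So it contains a $1$-full gallery all of whose walls cut $Q$. The reflections in the walls of a $1$-full gallery generate $W_T$. Therefore, $J \cup J^\perp = T$, and $J=T$ since $T$ is connected.
\end{proof}

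\begin{prop} \label{prop:sep}
Let $X$ be an asymptotic cone of a building $\Delta$ of type $(W,S)$, and let $T \subset S$ be indefinite. Let $\gamma_n$ be $T$-galleries whose endpoints converge to $p,q \in X$. Suppose $\gamma_n$ contains a $k_n$-full gallery $I_n$ of length $o(r_n)$, where $k_n \to \infty$, and let $c_n \in I_n$. Then every path from $p$ to $q$ meets the leaf $\beta = \lim R_{T^\perp}(c_n)$.
\end{prop}
\begin{proof}
The map $\delta(c_n, \cdot): \Delta \to W$ is $1$-Lipschitz and restricts to an isomorphism on an apartment containing $\gamma_n$. By (B4), the distance from $z$ to $R_{T^\perp}(c_n)$ equals the distance from $\delta(c_n,z)$ to $W_{T^\perp}$. The limit of these maps therefore carries a counterexample in $X$ to a counterexample in a cone of $W$. So, assume $\Delta = W$ and $c_n = 1$.

Suppose a path from $p$ to $q$ misses $\beta$. By compactness, there are points $p = z^0, \ldots, z^l = q$ with $d(z^i,z^{i+1}) < d(z^i,\beta)$. Choose sequences $z^i_n$ representing them so that $z_n^0$ and $z_n^l$ are the endpoints of $\gamma_n$. Let $N$ be given by Theorem~\ref{thm:grid}. By Lemma~\ref{lemma:chain}, $I_n$ passes through a uniform chain of $lN$ walls with closure $W_T$. Each of these walls separates $z_n^0$ from $z_n^l$. Hence, for some $i$, there are $N$ of them, say $H_1, \ldots, H_N$, that separate $z^i_n$ from $z_n^{i+1}$.

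Consider the walls separating $z_n^i$ from $W_{T^\perp}$. Discard those that cut $\{z_n^i,z_n^{i+1}\}$ or $I_n$. At least
\[ d(z_n^i, W_{T^\perp}) - d(z_n^i,z_n^{i+1}) - o(r_n) \]
walls remain, and this number tends to infinity. Each remaining wall separates $\{z_n^i,z_n^{i+1}\}$ from $I_n$, so it crosses $H_1, \ldots, H_N$. Since $T$ is not affine, (C4) and Theorem~\ref{thm:grid} show that the reflection in some remaining wall centralizes $W_T$. By (C1) this wall cuts $W_{T^\perp}$, a contradiction.
\end{proof}

\begin{construction} \label{const:h}
Let $T$ be indefinite, and let $\lambda = \lim R_{T^\perp}(x_n)$ be a leaf in $X$. By (C2), there is a bi-infinite $T$-gallery $\alpha_n$ through $x_n$ whose type is a fixed periodic word using every letter of $T$. By (B1), the limit of the sets $\alpha_n \times R_{T^\perp}(x_n)$ is a closed subset $F = \R \times \lambda$ of $X$. Let $\lambda_t = \{t\} \times \lambda$, so that $\lambda_0 = \lambda$. Apply Proposition~\ref{prop:sep} to subgalleries $I_n \subset \alpha_n$ of length $\lfloor\sqrt{r_n}\rfloor$. Since $\lambda$ is path connected, we find that every path from $\lambda_a$ to $\lambda_b$ meets $\lambda_t$ whenever $a<t<b$.

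Define $\rho: X \to \R$ as follows. Given $z \in X$, choose a path from $z$ to $F$, and set $\rho(z) = t$ if its first point in $F$ lies in $\lambda_t$. Two choices giving different values $a<b$ would yield a path from $\lambda_a$ to $\lambda_b$ that otherwise misses $F$. So $\rho$ is well defined, and it is locally constant on $X \setminus F$. Considering the first and last points of a geodesic that lie in $F$ shows that $\rho$ is $1$-Lipschitz.
\end{construction}

The case $T=S$ gives the following, which also follows from work of Caprace--Fujiwara~\cite{capracefujiwara}.

\begin{cor} \label{cor:cutpoint}
Every asymptotic cone of a building of indefinite type has a cut point.
\end{cor}

\section{Residues preserved by quasi-isometries} \label{sec:residues}

In this section and the next, $\Delta$ and $\Delta'$ are buildings of types $(W,S), (W',S') \in \cS$.

\subsection{Atomic leaves}

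Let $X$ and $Y$ be asymptotic cones of $\Delta$ and $\Delta'$.

\begin{outline}
An atomic leaf of $X$ belongs to a family of parallel separating leaves, which we record by a function. After transporting the function to $Y$, we choose a smallest type $T$ of leaf on which it varies. The separating leaves are not points, and this forces $T^\perp$ to be non-spherical. They have small dimension, and this forces $T^\perp$ to contain an atom along whose leaves the function is constant. One of these leaves then lies in the image of a member of the original family.
\end{outline}

\begin{prop} \label{prop:leaf}
Let $f:X \to Y$ be a homeomorphism, let $\lambda \subset X$ be an atomic leaf, and let $\epsilon>0$. There is an atomic leaf $\mu \subset Y$ with $f^{-1}(\mu) \subset N_\epsilon(\lambda)$.
\end{prop}
\begin{proof}
Let $B$ be the type of $\lambda$. By Lemma~\ref{lemma:atoms}(3), Construction~\ref{const:h} applies to $\lambda$ and the indefinite set $B^\perp$. With the notation of that construction, define a continuous non-constant function $h: Y \to [0,\epsilon]$ by
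\[ h = \max\bigl(0, \min(\rho \circ f^{-1}, \epsilon)\bigr). \]
If $h(y) = t \in (0,\epsilon)$ and $h$ is not locally constant at $y$, then $y \in f(\lambda_t)$. In particular, if $h(p)<t<h(q)$, then every path from $p$ to $q$ meets $f(\lambda_t)$. By Lemma~\ref{lemma:dim}, $h$ is constant on every subset of $Y$ homeomorphic to $\R^m$ with $m \geq 6$.

\smallskip
\noindent {\it Claim 1:} The function $h$ is constant on every leaf of type $A \subset S'$ if (a) $|A| \leq 6$, or (b) $A$ is affine, or (c) $A^\perp$ contains an affine set with at least six elements.

\begin{proof}[Proof of Claim 1]
We may assume $A$ is non-spherical. An infinite Coxeter group has no longest element, so every $A$-gallery extends to a bi-infinite $A$-gallery. Thus, two given points of the leaf lie on a line that is a limit of bi-infinite $A$-galleries. In case (a), take the product of this line with five lines whose types are the atoms of Lemma~\ref{lemma:atoms}(2). In case (c), take its product with a limit of apartments of the given affine type. In case (b), we may assume $|A| \geq 7$, and the two points lie in a limit of apartments of type $A$. Each time, the two points lie in a set homeomorphic to $\R^m$ with $m \geq 6$.
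\end{proof}

The space $Y$ is itself a leaf. So there is a minimal set $T \subset S'$ such that $h$ is non-constant on some leaf $Z$ of type $T$. The set $T$ is connected, since otherwise $Z$ is a product of leaves of smaller types. By Claim~1, $T$ is indefinite.

Let $\gamma = \lim \gamma_n$ be a limit of $T$-galleries in $Z$, parametrized by length, such that $h$ is smaller at the initial point than at the terminal point. Choose $t_0<t_1<t_2<t_3$ strictly between these two values, and let $u_i$ be the first time at which $h \circ \gamma$ equals $t_i$. Then $u_0<u_1<u_2<u_3$. The function $h \circ \gamma$ is not locally constant at $u_i$, so $\gamma(u_i) \in f(\lambda_{t_i})$.

\smallskip
\noindent {\it Claim 2:} The set $T^\perp$ is not spherical.

\begin{proof}[Proof of Claim 2]
Choose subgalleries of $\gamma_n$ converging to $\gamma([u_1,u_2])$, and let $k_n \geq 0$ be the largest number of disjoint $1$-full galleries in the $n$th one. This subgallery is a concatenation of at most $2k_n+1$ galleries, each of which omits a letter of $T$. If $k_n$ were bounded, then minimality of $T$ would give $t_1=t_2$. So $k_n \to \infty$. The subgallery contains $\lfloor \sqrt{k_n} \rfloor$ disjoint galleries that are $\lfloor \sqrt{k_n} \rfloor$-full, and the shortest of these has length $o(r_n)$.

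If $T^\perp$ is spherical, then Proposition~\ref{prop:sep} yields $u \in [u_1,u_2]$ such that every path from $\gamma(u_0)$ to $\gamma(u_3)$ contains the point $\gamma(u)$. However, $\gamma(u_0)$ and $\gamma(u_3)$ lie in $f(F)$, and $F = \R \times \lambda$ remains path connected when a point is removed. This is a contradiction.
\end{proof}

Let $B' \subset T^\perp$ be a minimal non-spherical set. By (C3) and Claim~1(c), $B'$ is an atom. Choose $p_n \in \gamma_n$ converging to $\gamma(u_0)$, and let $\mu = \lim R_{B'}(p_n)$. The leaf $\lim R_{T \cup B'}(p_n)$ is a product $Z \times \mu$, in which $\mu$ is the fiber over $\gamma(u_0)$. By Claim~1(a), the restriction of $h$ to this product depends only on the first coordinate. Thus, at every point of $\mu$, the function $h$ equals $t_0$ and is not locally constant. Therefore, $f^{-1}(\mu) \subset \lambda_{t_0} \subset N_\epsilon(\lambda)$.
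\end{proof}

\begin{cor} \label{cor:leaf}
Let $f:X \to Y$ be a $\kappa$-bi-Lipschitz homeomorphism, let $\lambda \subset X$ be an atomic leaf, and let $\eta>0$. There is an atomic leaf $\mu \subset Y$ with $f(\lambda) \subset N_\eta(\mu)$.
\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:leaf} to $f$ and then to $f^{-1}$. We obtain atomic leaves $\mu \subset Y$ and $\nu \subset X$ with $f^{-1}(\mu) \subset N_\epsilon(\lambda)$ and $f(\nu) \subset N_\epsilon(\mu)$. So $\nu \subset N_c(\lambda)$, where $c = (\kappa+1)\epsilon$. Since $\nu$ is unbounded, Lemma~\ref{lemma:overlap} shows that the residues defining $\nu$ and $\lambda$ are parallel. By (B3), $\lambda \subset N_c(\nu)$. Hence, $f(\lambda) \subset N_{\kappa c+\epsilon}(\mu)$, which suffices if $\epsilon$ is small.
\end{proof}

\subsection{From the cone to the building}

\begin{prop} \label{prop:coarse}
For every $\kappa \geq 1$ there exists $r_0$ so that the following holds for every $\kappa$-quasi-isometry $f:\Delta \to \Delta'$. If $R$ is a core residue of rank at most $26$, then there is a core residue $R'$ with $f(R) \approx R'$. If $R$ is atomic, then $R'$ is atomic and $f(P(R)) \subset N_{r_0}(P(R'))$.
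\end{prop}
\begin{proof}
Let $\eta = 1/(20\kappa)$. There is an integer $r_0$ such that for every $f$, every atomic residue $R$, every $x \in R$, and every integer $r \geq r_0$, some atomic residue $Q(R,x,r)$ satisfies
\[ f(R \cap N_r(x)) \subset N_{\eta r}(Q(R,x,r)). \]
Indeed, suppose there are counterexamples $f_n,R_n,x_n,r_n$ with $r_n \to \infty$. The maps $f_n$ induce a bi-Lipschitz homeomorphism between the cones with scales $r_n$ based at $x_n$ and $f_n(x_n)$. By Corollary~\ref{cor:leaf}, the image of $\lim R_n$ lies in the $\eta/2$-neighborhood of an atomic leaf $\lim Q_n$. This contradicts the existence of $y_n \in R_n \cap N_{r_n}(x_n)$ with $d(f_n(y_n),Q_n)>\eta r_n$.

Enlarge $r_0$ so that $r/\kappa - \kappa > 12\eta r + D_0$ for $r \geq r_0$, where $D_0 = D_0(W',S')$. Given $R$ and $x$, choose $x_r \in R$ at distance $r$ from $x$. By Lemma~\ref{lemma:overlap}, for every residue $Q$,
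\begin{equation} \label{eqn:overlap}
f(x), f(x_r) \in N_{3\eta r}(Q) \quad \Longrightarrow \quad Q(R,x,r) \preceq Q.
\end{equation}
Taking $Q = Q(R,x,r+1)$ shows that the parallel class of $Q(R,x,r)$ is independent of $r$. If $R_1$ is parallel to $R$ and $y \in R_1$, then the hypothesis of \eqref{eqn:overlap} holds for $Q = Q(R_1,y,2r)$ once $r$ is large. So this parallel class depends only on the parallel class of $R$. Let $R^*$ be a member of it. Every chamber of $P(R)$ lies in a residue parallel to $R$, so
\begin{equation} \label{eqn:P}
f(P(R)) \subset N_{r_0}(P(R^*)).
\end{equation}

Apply the same argument to a quasi-inverse $\bar f$ and to $R^*$. We obtain an atomic residue $R^{**} \subset \Delta$ with $P(R) \preceq P(R^{**})$. Let $B$ and $E$ be the types of $R$ and $R^{**}$. By Lemma~\ref{lemma:residues}(2), $B^\perp \subset E \cup E^\perp$. By Lemma~\ref{lemma:atoms}(3), it follows that $B^\perp \subset E^\perp$ and $E \subset B^{\perp\perp} = B$. So $E=B$, and $R$ is parallel to a residue of type $E$ in $P(R^{**})$. Thus, $R$ and $R^{**}$ are parallel, and $f(P(R)) \approx P(R^*)$.

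Call a residue {\it tame} if its image is at finite Hausdorff distance from a residue. We have shown that $P(R)$ is tame when $R$ is atomic. By Lemma~\ref{lemma:residues}(1), a nonempty intersection of two tame residues is tame. Now let $R = R_J(x)$, where $J$ is a core and $|J| \leq 26$. By Lemma~\ref{lemma:atoms}(1), $R$ is the intersection of the residues $P(R_B(x))$ over all atoms $B \subset J^\perp$. Hence, $f(R) \approx Q$ for some residue $Q$. By (B1), we may assume that the type of $Q$ has no spherical component.

If $R$ is atomic, then \eqref{eqn:overlap} for large $r$ gives $R^* \preceq Q \approx f(R)$. In the same way, $R \approx R^{**} \preceq \bar f(R^*)$. So $f(R) \approx R^*$, and by \eqref{eqn:P} we may take $R'=R^*$. If $R$ is not atomic, then $J$ is indefinite. By Corollary~\ref{cor:cutpoint}, $R$ is not quasi-isometric to a product of two unbounded residues, so the type of $Q$ is connected. This type contains an atom by the atomic case and Lemma~\ref{lemma:residues}(2). Take $R'=Q$.
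\end{proof}

By Lemma~\ref{lemma:residues}(2), the residue $R'$ is unique up to parallelism. So its type and the residue $P(R')$ are determined by $R$ and $f$.

\begin{lemma} \label{lemma:relations}
Let $R$ and $Q$ be core residues of rank at most $26$ with a common chamber.
\begin{enumerate}
\item If $R \subsetneq Q$, then $R'$ is parallel to a proper residue of $Q'$.
\item If $R$ is atomic of type $B$ and the type of $Q$ lies in $B^\perp$, then $Q'$ is parallel to a residue in $P(R')$, and its type lies in $(B')^\perp$, where $B'$ is the type of $R'$.
\item If $\rk Q \leq 20$, then $\rk Q' = \rk Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $R' \preceq Q'$ and $R' \not\approx Q'$, so Lemma~\ref{lemma:residues}(2) applies. In (2), $Q \subset P(R)$, so $Q' \preceq P(R')$, and we may assume $Q' \subset P(R')$. The type of $Q'$ is connected, so it lies in $B'$ or in $(B')^\perp$. In the first case $Q' \approx R'$, whereas $Q \not\approx R$.

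For (3), let $e(Q) = \rk Q' - \rk Q$. Let $R \subset Q$ be atomic, and let $k = \rk Q - \rk R \leq 18$. There is a sequence of $k$ proper inclusions of core residues from $R$ to $Q$, so $\rk Q' - \rk R' \geq k$ by (1). Assume $R' \subset Q'$. If the inequality were strict, then $Q'$ would contain a sequence of $k+1$ proper inclusions of core residues of rank at most $24$ that begins with $R'$. Applying (1) to $\bar f$ would give $\rk Q - \rk R > k$. Hence, $e(Q) = e(R)$.

It remains to treat an atomic residue $R = R_B(x)$. Choose $s \in \p B$ and an atom $E \subset B^\perp$ with $s \in \p E$. Let $R_1 = R_E(x)$ and $Q = R_{B \cup \{s\} \cup E}(x)$. Then $e(R) = e(Q) = e(R_1)$. The types of $R'$ and $R_1'$ are disjoint, no edge joins them, and both lie in the connected type of $Q'$. So $\rk Q' \geq \rk R' + \rk R_1' + 1$, which says $e(R) \geq 2e(R)$. Thus, $\rk R' \leq \rk R$. The same argument for $\bar f$ gives equality.
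\end{proof}

\section{Rigidity} \label{sec:rigidity}

\begin{notation}
Fix a $\kappa$-quasi-isometry $f:\Delta \to \Delta'$ and a chamber $x \in \Delta$. If $J$ is a core with $|J| \leq 20$, let $J' \subset S'$ be the type of $R_J(x)'$, and let $P_J = P(R_J(x)')$. The residue $P_J$ has type $S' \setminus \p J'$. Say $I$ and $J$ are {\it compatible} if $P_I \cap P_J \neq \emptyset$. Lemma~\ref{lemma:relations} gives the following.
\begin{itemize}
\item $|J'| = |J|$.
\item If $I \subset J$, then $I' \subset J'$, and $I$ and $J$ are compatible.
\item If $B$ is an atom and $J \subset B^\perp$, then $J' \subset (B')^\perp$, and $B$ and $J$ are compatible.
\end{itemize}
All atoms chosen in this section exist by Lemma~\ref{lemma:atoms}(1).
\end{notation}

\subsection{Recovering the generators}

\begin{lemma} \label{lemma:sigma}
There is a unique bijection $\sigma = \sigma_x: S \to S'$ so that for every core $J$ with $|J| \leq 10$ and every $s \in \p J$,
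\[ (J \cup \{s\})' = J' \cup \{\sigma(s)\} \quad \text{ and } \quad \sigma(s) \in \p J'. \]
Moreover, $\sigma(B) = B'$ for every atom $B$.
\end{lemma}
\begin{proof}
The connected set $(J \cup \{s\})'$ consists of $J'$ and one more element $\sigma^J(s)$, which lies in $\p J'$. Suppose $E \subset J^\perp$ is an atom with $s \in \p E$. The set $(J \cup \{s\} \cup E)'$ consists of $J'$, $E'$, and one more element. Since $J' \subset (E')^\perp$, neither $\sigma^J(s)$ nor $\sigma^E(s)$ lies in $J' \cup E'$. So both are equal to this element. Given cores $J_1$ and $J_2$ with $s \in \p J_1 \cap \p J_2$, choose such an atom $E$ in $(J_1 \cup J_2)^\perp$. Then $\sigma^{J_1}(s) = \sigma^E(s) = \sigma^{J_2}(s)$. Every $s$ lies in $\p J$ for some atom $J$, so this defines a map $\sigma$.

Let $s \neq t$. Choose an atom $B \subset \{s\}^\perp$ with $t \in \p B$, and then an atom $E \subset (B \cup \{t\})^\perp$ with $s \in \p E$. Then $\sigma(t) \in (B \cup \{t\})' \subset (E')^\perp$, while $\sigma(s) \in \p E'$. So $\sigma$ is injective. The same argument for a quasi-inverse shows $|S'| \leq |S|$. Hence, $\sigma$ is a bijection.

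Finally, let $B$ be an atom and $s \in B$. Choose an atom $E \subset (B \setminus \{s\})^\perp$ with $s \in \p E$. Adding the elements of $E$ to $B$ one at a time, keeping the set connected, shows $(B \cup E)' = B' \cup \sigma(E)$. This set contains $(E \cup \{s\})'$, so it contains $\sigma(s)$. As $s \notin E$, we have $\sigma(s) \in B'$. Since $|B'|=|B|$, it follows that $\sigma(B)=B'$.
\end{proof}

\subsection{Recovering the chambers}

\begin{prop} \label{prop:chamber}
The residues $P_B$, where $B$ ranges over the atoms of $S$, have exactly one common chamber.
\end{prop}
\begin{proof}
All cores in this proof have at most six elements.

\smallskip
\noindent {\it Claim:} Suppose an atom $B$ and a core $J$ are not compatible. Then there exists $v \in J$ with $\sigma(v) \in \p B'$ such that $v \notin \p M$ for every core $M$ compatible with both $B$ and $J$.

\begin{proof}[Proof of Claim]
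By Lemma~\ref{lemma:residues}(3), some element $\sigma(v) \in \p B'$ belongs to the type of every residue that meets $P_B$ and $P_J$. If $v \in \p M$, then $\sigma(v) \in \p M'$, so $\sigma(v)$ is not in the type of $P_M$. This proves the last assertion. We have $v \notin B$ because $\sigma(B) = B'$. If also $v \notin J$, there is an atom $M \subset (B \cup J)^\perp$ with $v \in \p M$. This atom is compatible with $B$ and $J$, a contradiction.
\end{proof}

First, let $B$ and $E$ be atoms with $E \subset B^\perp$, and let $e \in \p E$. We show $B$ is compatible with $E \cup \{e\}$. If not, the claim provides $v \in E \cup \{e\}$. Since $\sigma(E) = E' \subset (B')^\perp$, we must have $v=e \in \p E$. But $E$ is compatible with both $B$ and $E \cup \{e\}$, a contradiction.

Now suppose two atoms $B_1$ and $B_2$ are not compatible, and let $v \in B_2$ be given by the claim. By (S1) applied to $(B_1 \cup B_2) \setminus \{v\}$, the vertex $v$ has a neighbor $e \notin B_1 \cup B_2$. Choose an atom $E \subset (B_1 \cup B_2)^\perp$ with $e \in \p E$. By the previous paragraph, $M = E \cup \{e\}$ is compatible with $B_1$ and with $B_2$. Since $v \in \p M$, this is a contradiction.

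So the residues $P_B$ pairwise intersect, and they have a common chamber by (B2). Every element of $S'$ lies in $\p B'$ for some atom $B \subset S$. Hence, their types have empty intersection, and the common chamber is unique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi(x)$ be the chamber given by Proposition~\ref{prop:chamber}. By Proposition~\ref{prop:coarse}, $d(f(x),P_B) \leq r_0$ for each atom $B$. By Lemma~\ref{lemma:residues}(1), $d(f(x),\phi(x)) \leq C$, where $C$ is $r_0$ times the number of atoms.

Let $\bar\phi$ be the map obtained from a quasi-inverse of $f$. If $R$ is an atomic residue through $x$, then $R'$ can be chosen through $\phi(x)$, so $\bar\phi(\phi(x)) \in P(R)$. By Lemma~\ref{lemma:atoms}(1), these residues $P(R)$ have only $x$ in common. Thus, $\bar\phi \circ \phi$ is the identity. By symmetry, $\phi$ is a bijection with inverse $\bar\phi$.

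Suppose $\delta(x,y) = s \in S$. For each $t \neq s$, there is an atom $B \subset \{s\}^\perp$ with $t \in \p B$. The residues $R_B(x)$ and $R_B(y)$ are parallel, so $\phi(x)$ and $\phi(y)$ both lie in $P_B$, whose type omits $\sigma_x(t)$. Therefore, $\delta'(\phi(x),\phi(y)) = \sigma_x(s)$.

Next, we show $\sigma_x = \sigma_y$. Exchanging $x$ and $y$ above gives $\sigma_x(s) = \sigma_y(s)$. If $t \in \{s\}^\perp$, let $J \subset \{s\}^\perp$ be an atom with $t \in \p J$. If $t$ is a neighbor of $s$, let $J = B \cup \{s\}$, where $B \subset \{t\}^\perp$ is an atom with $s \in \p B$. In both cases $t \in \p J$, the residues of type $J$ through $x$ and $y$ are parallel or equal, and the same holds for the type $J \cup \{t\}$. So $\sigma_x(t) = \sigma_y(t)$.

Thus, $\sigma = \sigma_x$ does not depend on $x$. The same statements hold for $\bar\phi$, so $\phi$ is an isomorphism of chamber graphs that changes the types of edges by $\sigma$. A residue of type $\{s,t\}$ has diameter $m_{st}$, so $\sigma$ is an isomorphism of Coxeter systems. The Weyl distance is given by the types of minimal galleries. Hence, $\phi$ is an isomorphism of buildings.

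If $\psi$ is any isomorphism at finite distance from $f$, then we may take $R' = \psi(R)$ for every atomic residue $R$. So $\psi(x)$ lies in every $P_B$, and $\psi(x) = \phi(x)$. This proves the last assertion.
\end{proof}

\subsection{Consequences for groups}

\begin{proof}[Proof of Corollary~\ref{cor:thick}]
Let $\theta:G \to \Delta$ be a quasi-isometry with quasi-inverse $\bar\theta$. The maps $\theta \circ g \circ \bar\theta$, for $g \in G$, are quasi-isometries with uniform constants. So each is uniformly close to an automorphism $\phi_g$. By uniqueness, $g \mapsto \phi_g$ is a homomorphism. The orbit map $g \mapsto \phi_g(\theta(1))$ is at bounded distance from $\theta$, so it is a quasi-isometry. Since $\Delta$ is locally finite, the action is proper and cocompact. This proves (1).

An isomorphism $\iota$ of uniform lattices induces a quasi-isometry $f$ such that $f \circ g$ and $\iota(g) \circ f$ are at bounded distance for each $g$. If $\phi$ is the isomorphism close to $f$, then $\phi \circ g = \iota(g) \circ \phi$ by uniqueness. This proves (2).

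A complete Kac--Moody group over $\F_q$ is a compactly generated locally compact group. It acts continuously, properly, and chamber-transitively on a building whose type is its Weyl group and whose panels have $q+1$ chambers; see~\cite{marquis}. So the group is quasi-isometric to this building, and (3) follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coxeter}]
The automorphism group of the thin building $W$ is $W \rtimes \Aut(W,S)$, so (1) and (3) are cases of Theorem~\ref{thm:main}. This group acts on $W$ transitively with finite stabilizers. Hence, the action in Corollary~\ref{cor:thick}(1) has finite kernel and image of finite index. The converse in (2) is clear.
\end{proof}

\section{Explicit and random diagrams} \label{sec:random}

\begin{example} \label{ex:plane}
Every labeling of the incidence graph of a finite projective plane of order $q \geq 31$ defines a system in $\cS$. Indeed, a vertex $s \notin A$ has $q+1$ neighbors, and each element of $A$ is equal or adjacent to at most one of them. This gives (S1). For (S2), let $|A| \leq 5$, and let $s,t \in A^\perp$ be points of the plane. Choose a line $l \in A^\perp$ through $s$, and suppose it misses $t$. At least $q-4$ points of $l$ lie in $A^\perp$. They are joined to $t$ by distinct lines, at most five of which lie outside $A^\perp$. So $s$ and $t$ are connected in $A^\perp$. Finally, every line in $A^\perp$ contains a point in $A^\perp$.
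\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By passing to subsequences, we may treat the ranges $p \geq n^{-1/40}$ and $p \leq n^{-1/40}$ separately.

Suppose $p \geq n^{-1/40}$. Fix $31$ vertices and a subset of them. Any other vertex is adjacent, among these $31$, to exactly this subset with probability at least $n^{-31/40}$. So the probability that some such pattern is realized by no vertex is at most $(2n)^{31}\exp(-(n-31)n^{-31/40})$, which tends to zero. If every pattern is realized, then (S1) holds. So does (S2), since any two vertices of $A^\perp$ have a common neighbor in $A^\perp$.

Suppose $p \leq n^{-1/40}$, and let $d = np \geq (1+\epsilon)\log n$. By Chernoff's bounds, there exists $\eta = \eta(\epsilon)>0$ such that, with high probability, every valence lies between $\eta d$ and $10d$. Let $b = d/\sqrt{\log n}$, so $b \to \infty$. Two given vertices have at least $b$ common neighbors with probability at most $(enp^2/b)^b \leq n^{-b/50}$ for large $n$. So with high probability no two vertices do. On these events, if $|A| \leq 30$, then each $s \notin A$ has at least $\eta d - 30(b+1)$ neighbors in $A^\perp$. This number tends to infinity. Hence, (S1) holds, and for any fixed $j_0$, every component of every such set $A^\perp$ has at least $j_0$ vertices when $n$ is large.

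Fix $A$ with $|A| \leq 5$, and condition on the edges incident to $A$. We may assume that $m = |A^\perp|$ is at least $n-5-50d = (1-o(1))n$. The edges inside $A^\perp$ are still independent. The probability that $A^\perp$ has a component with between $j_0$ and $m/2$ vertices is at most
\[ \sum_{j_0 \leq j \leq m/2} \binom{m}{j}(1-p)^{j(m-j)} \;\leq\; \sum_{j_0 \leq j \leq m/2} \Bigl(\frac{em}{j}\, e^{-p(m-j)}\Bigr)^j. \]
Let $\tau = \min(\epsilon,1)/3$. Considering $j \leq n/\log n$ and $j > n/\log n$ separately, we see that the expression in parentheses is at most $n^{-\tau}$ for large $n$. So the sum is at most $2n^{-\tau j_0}$. There are $O(n^5)$ choices of $A$. Taking $j_0 > 6/\tau$ shows that (S2) holds with high probability.
\end{proof}

\end{document}
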